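\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\def\bbR{\mathbb{R}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\E{\mathcal{E}}
\def\om{\omega}
\def\ball{B^n_2}
\def\pf{\noindent {\bf Proof.} }
\def\done{\hfill$\Box$\vskip 2mm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{$L_p$ affine surface measures and their maximal inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the optimal damping problem for maximal averages over convex hypersurfaces in $\bbR^n$, $n\geq 3$. If the surface measure of an arbitrary convex body is multiplied by the power $1/n$ of the Gauss curvature, then the associated maximal operator is bounded on $L^r$ for all $r>n/(n-1)$. Neither exponent can be lowered. No smoothness or finite type condition is needed, and the bound is uniform in the body. Such an inequality was known for analytic hypersurfaces of finite type with $n\leq 5$. Cyclic inequalities then give the sharp range of exponents, up to its endpoint, for every $L_p$ affine surface measure with $p>0$.
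\end{abstract}

\section{Introduction and Overview of Results}

How large can the averages of a function over all spheres with a given center be? Stein \cite{Stein1976} for $n\geq3$, and Bourgain \cite{Bourgain} for $n=2$, proved that their supremum is bounded on $L^r(\bbR^n)$ exactly when $r>n/(n-1)$. This theorem depends on curvature. If the sphere is replaced by the boundary of a convex body $K$, the range of $r$ shrinks as $\partial K$ becomes flatter, and a single point of infinite type can leave only $r=\infty$. See \cite{ISS,NSW} for convex hypersurfaces of finite type.

\vskip 2mm
One can try to restore the full range by giving less weight to the flat parts. Let $\kappa$ be the Gauss curvature of $\partial K$, and put
$$\cM_\gamma f(x)=\sup_{t>0}\int_{\partial K}|f(x-ta)|\,\kappa(a)^{\gamma}\,d\cH^{n-1}(a).$$
The {\it optimal damping problem} asks for the smallest $\gamma$ such that $\cM_\gamma$ is bounded on $L^r$ for all $r>n/(n-1)$. Examples show that $\gamma\geq 1/n$ is necessary. Curvature damping was introduced by Sogge and Stein \cite{SS}, and was developed for convex hypersurfaces of finite type in \cite{CDMM,CM}; these works use larger powers of $\kappa$, or smooth minorants of $\kappa^{1/2}$. Marletta \cite{Marletta} reached $\gamma=1/2$ for plane curves under monotonicity and log-concavity conditions.

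\vskip 2mm
For $n\geq 3$, the best result known to us is due to Lee and Oh \cite{LeeOh}. They proved that $\gamma=1/n$ suffices when $n=3,4,5$ and the hypersurface is convex, analytic and of finite type, and that no smaller power does. Their proof rests on the optimal Fourier decay of $\kappa^{1/2}d\cH^{n-1}$, with a logarithmic loss for $n=5$. That decay is false in general for $n\geq6$, even for analytic convex hypersurfaces \cite{CDMM}. It is also false for some convex hypersurfaces of infinite type \cite{CZ}.

\vskip 2mm
The measures $\kappa^\gamma d\cH^{n-1}$ are familiar in convex geometry, where they are defined for all convex bodies. Up to a power of the support function, $\gamma=p/(n+p)$ gives the measure $\mu_p(K,\cdot)$ whose total mass is the $L_p$ affine surface area \cite{Hug,Lutwak,SW2004}. In \cite{Ye}, Ye studied this mass through the $L_p$ geominimal surface area. H\"older's inequality compares the curvature integral with an extremum over {\it convex} test bodies. One well chosen test body and the volume product then bound it by a volume, and cyclic inequalities carry the bound from one $p$ to another. Our argument for maximal averages resembles this scheme, with convex test functions in place of convex test bodies, and follows \cite{Ye} in using cyclic inequalities to change $p$. It yields the following answer to the damping problem.

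\vskip 2mm\noindent{\bf Theorem \ref{main}} {\em Let $n\geq3$, and let $K\subset R\ball$ be a convex body which contains a ball of radius $1/R$. For every $r>n/(n-1)$,
$$\|\cM_{1/n}f\|_r\leq C(n,r,R)\,\|f\|_r.$$}

The other powers of the curvature can then be treated as well.

\vskip 2mm\noindent{\bf Theorem \ref{range}} {\em Let $n\geq 3$ and $0<\gamma<1$.\\
(i). If $\frac1r<\min\{(n-1)\gamma,\,1-\gamma\}$, then $\|\cM_\gamma f\|_r\leq C(n,\gamma,r,R)\|f\|_r$ for all $K$ as in Theorem \ref{main}.\\
(ii). If $\frac1r>\min\{(n-1)\gamma,\,1-\gamma\}$, then $\cM_\gamma$ is unbounded on $L^r$ for some origin-symmetric convex body.}

\vskip 2mm
In affine invariant form, this is a maximal version of the $L_p$ affine isoperimetric inequality.

\vskip 2mm\noindent{\bf Corollary \ref{affine}} {\em Let $n\geq3$ and $p>0$, and let $K$ have its centroid or its Santal\'o point at the origin. If $r>\frac{n+p}{\min\{n,(n-1)p\}}$, then
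$$\Big\|\sup_{t>0}\int_{\partial K}|f(\cdot-ta)|\,d\mu_p(K,a)\Big\|_r\leq C(n,p,r)\,|K|^{\frac{n-p}{n+p}}\|f\|_r.$$}

We do not treat $n=2$, nor the endpoint in Theorem \ref{range} when $\gamma\neq1/n$.

\vskip 2mm
The proof uses several known ideas. The test functions solve a Monge--Amp\`ere obstacle problem (compare \cite{Savin}). Their geometry is analyzed by Macbeath regions and a cap covering \cite{BL,ELR}, and by a variant of the rolling lemma of Sch\"utt and Werner \cite{SW1990}. Optimal Fourier decay is replaced by a high--low argument, in the spirit of Guth, Solomon and Wang \cite{GSW}. The dyadic dilations are combined by a Calder\'on--Zygmund decomposition, as in Christ's work on rough operators \cite{Christ}.

\vskip 2mm
Section \ref{s2} fixes notation and records the results that we quote. Section \ref{s3} constructs the test functions and studies their sections. Theorem \ref{main} is proved in Section \ref{s4}. Section \ref{s5} contains the cyclic inequality and its consequences, including one for negative $p$.

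For unexplained material we refer to \cite{Gutierrez,Schneider,Stein1993}.

\section{Background and Notation}\label{s2}

Throughout, $n\geq3$ and $m=n-1\geq2$. Points of $\bbR^n$ are written $y=(y',y_n)$. The closed unit balls of $\bbR^n$ and $\bbR^m$ are $\ball$ and $B$. We write $|\cdot|$ for both Lebesgue measure and the Euclidean norm. For an origin-symmetric convex body $P$, its norm, support function and polar body are $\|\cdot\|_P$, $h_P$ and $P^\circ$. By John's theorem, for each convex body $S\subset\bbR^m$ there are a point $c$ and a centered ellipsoid $\E$ with
\begin{equation}\label{john}
c+\E\subset S\subset c+m\E.
\end{equation}

Let $\cK_0$ be the set of convex bodies in $\bbR^n$ with the origin in their interior. The outer unit normal $N_K$ and the generalized Gauss curvature $\kappa$ exist almost everywhere on $\partial K$, and $\int_{\partial K}\kappa\,d\cH^{n-1}\leq n|\ball|$. For $K\in\cK_0$ and $p\neq-n$, the {\it $L_p$ affine surface measure} is
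$$d\mu_p(K,a)=\kappa(a)^{\frac p{n+p}}\,\langle a,N_K(a)\rangle^{\frac{n(1-p)}{n+p}}\,d\cH^{n-1}(a).$$
Its total mass is denoted by $as_p(K)$. If $T$ is linear and invertible, then (see \cite{Hug,SW2004})
\begin{equation}\label{covariance}
\mu_p(TK,TU)=|\det T|^{\frac{n-p}{n+p}}\mu_p(K,U),\qquad U\subset\partial K.
\end{equation}

A convex function $u$ on a domain in $\bbR^m$ is twice differentiable almost everywhere. Its {\it Monge--Amp\`ere measure} is $U\mapsto|\partial u(U)|$. We quote three facts.

\vskip 1mm\noindent (a). The absolutely continuous part of this measure has density $\det D^2u$; see \cite{McCann}.

\noindent (b). The measure depends weakly continuously on $u$ under locally uniform convergence \cite[Chapter 1]{Gutierrez}.

\noindent (c). Let $u$ be convex and continuous on a closed ball $D$, with $\det D^2u\geq\om>0$ almost everywhere. Then there is a continuous convex $v\geq u$ on $D$, equal to $u$ on $\partial D$, whose Monge--Amp\`ere measure is $\om$ times Lebesgue measure. This combines the Dirichlet problem with the comparison principle \cite[Chapter 1]{Gutierrez}.

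\vskip 2mm
For a measure or a function $h$, let $h_t$ be its mass preserving dilate, so that $h_t*f(x)=\int f(x-ta)\,dh(a)$. We put $\widehat h(\zeta)=\int e^{-i\langle y,\zeta\rangle}dh(y)$. Maximal inequalities are asserted for continuous $f$ with compact support. It is therefore enough to prove them with $t$ restricted to an arbitrary finite set.

In Sections \ref{s2}--\ref{s4}, the constants $c,C>0$ depend only on $n$, on a size bound $C_0$, and, where they appear, on the parameters $N$ and $\epsilon$.

\begin{lemma}\label{sobolev}
Let $0<\rho\leq1$. Let $h$ be a smooth function supported in $C_0\ball$, with $|\widehat h(\zeta)|\leq\alpha(1+\rho|\zeta|)^{-n-1}$. Then
$$\Big\|\sup_{1\leq t\leq2}|h_t*f|\Big\|_2^2\leq C\alpha^2\rho^{-1}\min\Big\{\|f\|_2^2,\ \|f\|_1\sup_y\rho^{-n}\int_{y+\rho\ball}|f|\Big\}.$$
\end{lemma}
\pf By the support condition, $\widehat h$ is the convolution of itself with a fixed Schwartz function. So $\nabla\widehat h$ obeys the same bound as $\widehat h$, up to a constant. For $F(t)=h_t*f(x)$ we have
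$$\sup_{[1,2]}|F|^2\leq C\int_1^2(\rho^{-1}|F|^2+\rho|F'|^2)\,dt.$$
By Plancherel's theorem, the left side of the lemma is at most
$$C\alpha^2\rho^{-1}\int|\widehat f(\zeta)|^2(1+\rho^2|\zeta|^2)^{-n}d\zeta.$$
This gives the first bound. The last integral equals $\langle f,G_\rho*f\rangle$ for a fixed kernel with $|G(y)|\leq C(1+|y|)^{-n-1}$, which gives the second. \done

\section{Convex test functions and their sections}\label{s3}

Fix $\xi_0\in\bbR^m$ with $|\xi_0|\leq C_0$, and put $D_s=\xi_0+sB$. Let $\phi$ be convex on the interior of $D_5$, with $|\phi|\leq C_0$, and write $J=\det D^2\phi$. The function $\phi$ is $C$-Lipschitz on $D_4$, so $\int_{D_4}J\leq C$ by (a). Our test function is the largest convex minorant of $\phi$ whose curvature is bounded below.

\begin{proposition}\label{test}
For each $0<\om\leq1$ there is a convex function $\psi\leq\phi$ on $D_4$, with $|\psi|\leq C_0+8$, which has the following properties.\\
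(i). $\int_{\{\psi<\phi\}}J\leq\om|D_4|$.\\
(ii). If $S\subset D_3$ is a convex body and $0\leq\psi-l\leq h$ on $S$ for an affine function $l$, then $|S|\leq C\om^{-1/2}h^{m/2}$.
\end{proposition}
\pf Let $\cP$ be the set of continuous convex $u\leq\phi$ on $D_4$ with $\det D^2u\geq\om$ almost everywhere. It contains
$$u_0=\phi+\tfrac12\om^{1/m}(|\xi-\xi_0|^2-16).$$
It is closed under maxima, since the Hessians of two convex functions agree almost everywhere on the set where the functions agree. Put $\psi=\sup\cP$. As $u_0\leq\psi\leq\phi$, the function $\psi$ is continuous and equals $\phi$ on $\partial D_4$. It is the limit of an increasing sequence in $\cP$. Hence $\psi\in\cP$ by (a) and (b).

\vskip 2mm\noindent (i). Let $U=\{\psi<\phi\}$. Take a closed ball $D\subset U$ so small that $\max_D\psi<\min_D\phi$, and replace $\psi$ on $D$ by the function $v$ from (c). The new function is convex, because $v\geq\psi$ with equality on $\partial D$. It lies below $\phi$, because $v\leq\max_{\partial D}\psi$. So it belongs to $\cP$, and $v=\psi$. Therefore $|\partial\psi(U)|=\om|U|$.

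If an affine function $l$ supports $\phi$ at a point of $U$, then $l-\psi$ is positive at that point and is nonpositive outside $U$. Its maximum is thus attained in $U$. This shows $\partial\phi(U)\subset\partial\psi(U)$, and (i) follows from (a).

\vskip 2mm\noindent (ii). Take $c$ and $\E$ as in (\ref{john}). The subgradients of $\psi-l$ on $c+\frac12\E$ lie in $2h\E^\circ$. Hence $\om|\frac12\E|\leq(2h)^m|\E^\circ|$. Now use $|\E||\E^\circ|=|B|^2$ and $|S|\leq m^m|\E|$. \done

\noindent{\bf Remark.} Part (ii) resembles the volume product argument in \cite[Section 4]{Ye}, with $\E$ as the test body.

\vskip 2mm
We now fix $\om$ and $\psi$. Note that $\psi$ is $C$-Lipschitz on $D_3$. For $\xi\in D_2$ put
$$g_\xi(z)=\psi(z)-\psi(\xi)-\langle\nabla\psi(\xi),z-\xi\rangle\geq0.$$
On the null set where $\psi$ is not differentiable, $\nabla\psi(\xi)$ means any subgradient. This null set is omitted from all sets of points $\xi$ below.

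\begin{definition}
Let $0<\rho\leq1$ and $\xi\in D_2$. The section of height $h$ at $\xi$, and the cell at $\xi$, are
\begin{eqnarray*}
S(\xi,h)&=&\{z\in D_3:\ g_\xi(z)\leq h\},\\
P(\xi)&=&\{u\in B:\ \psi(\xi+u)+\psi(\xi-u)-2\psi(\xi)\leq\rho\}.
\end{eqnarray*}
\end{definition}

The cell is an origin-symmetric convex body. It depends continuously on $\xi$, it contains $c\rho B$, and $0\leq g_\xi\leq\rho$ on $\xi+P(\xi)$. It also has the usual property of Macbeath regions.

\begin{lemma}\label{macbeath}
If $\xi,\xi'\in D_2$ and $\xi'-\xi\in\frac1{16}P(\xi)$, then $\frac14P(\xi)\subset P(\xi')\subset4P(\xi)$.
\end{lemma}
\pf Suppose only that $\xi'-\xi\in\frac14P(\xi)$, and let $u\in\frac14P(\xi)$. Then $g_\xi(\xi'\pm u)\leq\rho/2$, so $u\in P(\xi')$. This proves the first inclusion. Under the stated hypothesis it gives $\xi-\xi'\in\frac14P(\xi')$, so the two points can be exchanged. \done

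The next lemma says that few points of moderate slope have a thin cell.

\begin{lemma}\label{thin}
Let $S\subset D_3$ be a convex body, $\theta\in\bbR^m$, $T\geq1$ and $H\geq T\rho$. Let $Y$ be the set of $\xi\in S\cap D_2$ such that
$$h_{S-S}(\nabla\psi(\xi)-\theta)\leq H\quad\mbox{and}\quad S-\xi\not\subset TP(\xi).$$
Then $|Y|\leq CH\rho^{-1}T^{-2}|S|$.
\end{lemma}
\pf The claim is trivial for $T\leq6$, so let $T>6$. Then $(S-S)/T\subset B$. Put $g=\psi-\langle\theta,\cdot\rangle$. For each $\xi\in Y$ there is $u\in(S-S)/T$ with $g_\xi(\xi+u)>\rho/2$.

Change coordinates affinely so that $B\subset S\subset mB$, and put $s=2m/T$. For $\xi\in Y$ we then have $|\nabla g(\xi)|\leq H/2$, and $g_\xi(\xi_1)>\rho/2$ at some $\xi_1$ with $|\xi_1-\xi|\leq s$. Define
$$\tilde g(x)=\min_z\{g(z)+H|x-z|\},$$
where $z$ runs over the image of $D_3$. This function is convex and $H$-Lipschitz on $\bbR^m$. At $\xi\in Y$ it has the same value and tangent plane as $g$. Let $\tilde g_\xi\geq0$ be $\tilde g$ minus that tangent plane.

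We claim that $\tilde g_\xi\geq\rho/2$ at some point within distance $2s$ of $\xi$. This is clear if $\tilde g(\xi_1)=g(\xi_1)$. Otherwise the minimum defining $\tilde g(\xi_1)$ is attained at some $z\neq\xi_1$. Then $\tilde g$ has slope $H$ along $[z,\xi_1]$, and by convexity also beyond $\xi_1$. With $e=(\xi_1-z)/|\xi_1-z|$, we get $\tilde g_\xi(\xi_1+se)\geq Hs/2\geq\rho$. The claim follows.

Let $\beta$ be the uniform probability density on $4sB$. A convex function is at most its mean over a centered ball. Hence $\tilde g*\beta-\tilde g\geq0$ everywhere, and the claim gives $\tilde g*\beta-\tilde g\geq2^{-m-1}\rho$ on $Y$. Take a fixed smooth $\chi\geq1_{mB}$ with compact support. Since $|\chi*\beta-\chi|\leq Cs^2$,
$$2^{-m-1}\rho|Y|\leq\int\chi\,(\tilde g*\beta-\tilde g)=\int(\chi*\beta-\chi)(\tilde g-\tilde g(0))\leq Cs^2H.$$
As $|S|\geq|B|$, the lemma follows. \done

Fix $A\geq1$. For $\xi\in D_2$, let $T(\xi)$ be the least $T\in\{1,2,4,\dots\}$ such that
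\begin{equation}\label{class}
S(\xi,AT\rho)\subset\xi+TP(\xi).
\end{equation}
Since $P(\xi)\supset c\rho B$, we have $T(\xi)\leq C/\rho$. Put $Y_T=\{\xi\in D_2:T(\xi)=T\}$.

\begin{proposition}\label{classes}
(i). $|Y_T|\leq CA/T$.\\
(ii). For every $\theta\in\bbR^m$,
$$\big|\{\xi\in Y_T:\ h_{P(\xi)}(\nabla\psi(\xi)-\theta)\leq A\rho/2\}\big|\leq CA^{1+m/2}\,\om^{-1/2}\,T^{-1}(T\rho)^{m/2}.$$
\end{proposition}
\pf Put $h=AT\rho$. If $T\geq2$ and $\xi\in Y_T$, then the minimality of $T$ gives
\begin{equation}\label{notin}
S(\xi,h)-\xi\not\subset\tfrac T2P(\xi).
\end{equation}

\noindent (i). We may assume $T\geq2$. For each $\xi\in Y_T$, choose $c_\xi$ and $\E_\xi$ as in (\ref{john}) for $S(\xi,h)$. Call $c_\xi+\frac12\E_\xi$ the core of $\xi$. The volumes of the cores are bounded below. So there is a finite maximal family of points $\xi_j$ with disjoint cores. Write $c_j,\E_j,g_j$ for their data. Then $\sum_j|\E_j|\leq C$.

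Let $\xi\in Y_T$. Its core meets the core of some $\xi_j$ at a point $z$. For $u\in\frac12\E_\xi$ we have $z\pm u\in S(\xi,h)$, so $\psi(z+u)+\psi(z-u)-2\psi(z)\leq2h$. Therefore $g_j(z+u)\leq2h+2g_j(z)\leq4h$, and
$$z+\tfrac12\E_\xi\subset S(\xi_j,4h)\subset\xi_j+4\big(S(\xi_j,h)-\xi_j\big).$$
It follows that $\E_\xi\subset8m\E_j$, and so $S(\xi,h)\subset S_j:=D_3\cap(c_j+C\E_j)$. In the same way, $g_\xi\leq4h$ on $z+\frac12\E_j$. The affine function $g_\xi-g_j$ is thus bounded by $4h$ on that ellipsoid, which gives
$$h_{S_j-S_j}(\nabla\psi(\xi)-\nabla\psi(\xi_j))\leq Ch.$$
By (\ref{notin}) and Lemma \ref{thin}, applied with $T/2$, the points $\xi$ assigned to $j$ have measure at most $CAT^{-1}|\E_j|$. Now sum over $j$.

\vskip 2mm\noindent (ii). Put $g=\psi-\langle\theta,\cdot\rangle$ on $D_3$, and $S=\{g\leq\min g+2h\}$. Proposition \ref{test} gives $|S|\leq C\om^{-1/2}h^{m/2}$. Let $\xi$ belong to the set in question, and write $P=P(\xi)$. Then
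\begin{equation}\label{tilt}
|g(z)-g(\xi)-g_\xi(z)|\leq\tfrac12A\rho\|z-\xi\|_P.
\end{equation}
If $\|z-\xi\|_P>T$, then (\ref{class}) and convexity give $g_\xi(z)\geq A\rho\|z-\xi\|_P$. For such $z$ we obtain
$$g(z)\geq g(\xi)+\tfrac12A\rho\|z-\xi\|_P.$$
Consequently $S\subset\xi+4TP$, and $g$ attains its minimum in $\xi+TP$. The first statement gives $h_{S-S}(\nabla\psi(\xi)-\theta)\leq4h$. The second, with (\ref{tilt}), gives $g(\xi)\leq\min g+h/2$. Using (\ref{class}) and (\ref{tilt}) once more, we find $S(\xi,h)\subset S$.

For $T=1$, the bound follows from $\xi\in S$. For $T\geq2$, it follows from (\ref{notin}) and Lemma \ref{thin}, which bound the measure by $CAT^{-1}|S|$. \done

\section{The damped maximal inequality}\label{s4}

We keep the notation of Section \ref{s3}. Fix a smooth $w$ with $1_{D_1}\leq w\leq1_{D_{5/4}}$. Let $\nu$ be the image of $w(\xi)d\xi$ under $\xi\mapsto(\xi,\psi(\xi))$. Fix also a smooth probability density $\varphi$ on $\bbR^n$, supported in $c\ball$ for a small $c$. We begin with a crude estimate, which disposes of very high frequencies.

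\begin{lemma}\label{crude}
For $0<s\leq1$, and with $t$ ranging over any finite subset of $[1,2]$,
$$\Big\|\sup_t|(\nu-\nu*\varphi_s)_t*f|\Big\|_2\leq C\om^{-1/2}s^{1/4}\|f\|_2.$$
\end{lemma}
\pf We first show that
\begin{equation}\label{decay}
|\widehat\nu(\zeta)|\leq C\om^{-1/2}|\zeta|^{-3/4}.
\end{equation}
Write $\zeta=(\zeta',\tau)$; by conjugation we may assume $\tau\geq0$. The phase $g=\langle\zeta',\cdot\rangle+\tau\psi$ is convex on $D_3$. Put $S_k=\{g\leq\min g+2^k\}$ for $k\geq0$.

Use polar coordinates about a minimum point of $g$, and let $r_k$ be the length of a given ray inside $S_k$. Between $r_k$ and $r_{k+1}$, the radial derivative of $g$ is monotone and at least $2^k/r_k$. By van der Corput's lemma, this interval contributes at most $C2^{-k}r_{k+1}^m$. Hence
$$|\widehat\nu(\zeta)|\leq C\sum_{k\geq0}2^{-k}|S_k|.$$
If $|\zeta'|$ exceeds a large multiple of $\tau$, then $g$ increases at rate at least $c|\zeta|$ in the direction of $\zeta'$, so $|S_k|\leq C2^k/|\zeta|$. Otherwise Proposition \ref{test} gives $|S_k|\leq C\om^{-1/2}(2^k/|\zeta|)^{m/2}$. Since $|S_k|\leq C$ and $m\geq2$, in both cases $|S_k|\leq C\om^{-1/2}(2^k/|\zeta|)^{3/4}$. This proves (\ref{decay}).

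By (\ref{decay}), the function $\nu*(\varphi_{\rho/2}-\varphi_\rho)$ satisfies the hypothesis of Lemma \ref{sobolev} with $\alpha=C\om^{-1/2}\rho^{3/4}$. Sum the resulting bounds over $\rho=s,s/2,s/4,\dots$. \done

The main estimate concerns functions that are not concentrated on small balls.

\begin{proposition}\label{local}
Let $N\geq1$ be an integer, $0<\delta\leq8^{-N}$ and $\ell>0$. Let $f$ be integrable, with $0\leq f\leq1$ and
\begin{equation}\label{frostman}
\int_{y+s\ball}f\leq\ell s^m\qquad(y\in\bbR^n,\ 0<s\leq1).
\end{equation}
Let $X\subset\bbR^n$ have finite measure, and let $t:X\to[1,2]$ be measurable with finitely many values. Then
$$\int_X\nu_{t(x)}*f(x)\,dx\leq C\delta^{-7/N}\om^{-\frac1m}(\ell|X|)^{\frac1m}\|f\|_1^{1-\frac1m}+C\om^{-\frac12}\delta^{\frac14}\big(|X|\,\|f\|_1\big)^{\frac12}.$$
\end{proposition}
\pf Put $\Lambda=\delta^{-1/N}\geq8$. For $0\leq k\leq N$, put $\rho_k=\delta\Lambda^k$ and $r_k=\frac32+\frac k{8N}$, and define
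$$u_k(y)=\rho_k^{-1}\,1\{y'\in D_{r_k},\ |y_n-\psi(y')|\leq\rho_k\}.$$
Since $\psi$ is Lipschitz, $\nu*\varphi_\delta\leq Cu_0$. By Lemma \ref{crude}, the term $\nu-\nu*\varphi_\delta$ contributes at most the second term of the assertion. It remains to treat $u_0$.

\vskip 2mm\noindent{\it Step 1: passing to the next scale.} Fix $k<N$, and use the cells $P(\xi)$ with $\rho=\rho_k$. Let $\E(\xi)$ be the John ellipsoid of $P(\xi)$. Take a smooth $b\geq0$ on $\bbR$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put
$$b_\xi(v)=|\E(\xi)|^{-1}\,b\big(16N\|v\|_{\E(\xi)}\big),\qquad D=D_{r_k+1/(16N)}.$$
Then
\begin{equation}\label{partition}
c\,1_{D_{r_k}}(z)\leq\int_Db_\xi(z-\xi)\,d\xi\leq C\,1_{D_{r_{k+1}}}(z).
\end{equation}
Indeed, by Lemma \ref{macbeath}, every $\xi$ that contributes lies in $z+P(z)$, and $|\E(\xi)|$ is comparable to $|P(z)|$. Conversely, if $z\in D_{r_k}$ and $\xi\in z+(128mN)^{-1}P(z)$, then $\xi\in D$ and $z-\xi\in(32N)^{-1}\E(\xi)$.

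Let $L=(n+1)N$ and $\chi(s)=b(s/4)$. Choose a real smooth $\vartheta$, supported in $[-1,1]$, with $\widehat\vartheta(\tau)=1+O(|\tau|^{2L})$. Split $\chi_\rho$ as the sum of
$$\chi^{\rm lo}=\chi_\rho*\vartheta_{\Lambda\rho/4}\qquad\mbox{and}\qquad\chi^{\rm hi}=\chi_\rho-\chi^{\rm lo}.$$
For a function $q$ on $\bbR$, write
$$\beta_\xi[q](y)=b_\xi(y'-\xi)\,q\big(y_n-\psi(\xi)-\langle\nabla\psi(\xi),y'-\xi\rangle\big).$$
Recall that $0\leq g_\xi\leq\rho$ on $\xi+P(\xi)$. Also $|\chi^{\rm lo}|\leq C/(\Lambda\rho)$, and $\chi^{\rm lo}(s)=0$ for $|s|>4\rho+\Lambda\rho/4$. So (\ref{partition}) gives
$$u_k\leq C\int_D\beta_\xi[\chi_\rho]\,d\xi,\qquad\Big|\int_D\beta_\xi[\chi^{\rm lo}]\,d\xi\Big|\leq Cu_{k+1}.$$
Take $A=2\Lambda^3$ in Proposition \ref{classes}, and put
$$h^{k,T}=\int_{D\cap Y_T}\beta_\xi[\chi^{\rm hi}]\,d\xi.$$
We have shown that $u_k\leq C'\sum_Th^{k,T}+C''u_{k+1}$ pointwise. Iterating $N$ times gives
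\begin{equation}\label{highlow}
u_0\leq Cu_N+\sum_{k<N}C_k\sum_Th^{k,T},\qquad0<C_k\leq C.
\end{equation}
There are at most $C\log(1/\delta)\leq C\Lambda$ pairs $(k,T)$. All these functions are supported in $C\ball$.

\vskip 2mm\noindent{\it Step 2: two bounds for a high frequency term.} Write $h=h^{k,T}$, $\rho=\rho_k$ and
$$I=\int_X|h_{t(x)}*f(x)|\,dx.$$
Because $P(\xi)\supset c\rho B$, the function $\beta_\xi[\chi^{\rm hi}]$ and its gradient have $L^1$ norms at most $C/\rho$. By the fundamental theorem of calculus in $t$, so does $\sup_{1\leq t\leq2}|\beta_\xi[\chi^{\rm hi}]_t|$. Proposition \ref{classes}(i) now yields
\begin{equation}\label{L1}
I\leq CA\,(T\rho)^{-1}\|f\|_1.
\end{equation}

At $\zeta=(\zeta',\tau)$, the Fourier transform of $\beta_\xi[\chi^{\rm hi}]$ has modulus at most
$$C\big(1+h_{P(\xi)}(\zeta'+\tau\nabla\psi(\xi))\big)^{-2L}\,(1+\rho|\tau|)^{-2L}\,\min\{1,(\Lambda\rho|\tau|)^{2L}\}.$$
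This is always at most $C(1+\rho|\zeta|)^{-2L}$. It is also at most $C\Lambda^{-2L}$, unless
$$|\tau|>(\Lambda^2\rho)^{-1}\quad\mbox{and}\quad h_{P(\xi)}(\nabla\psi(\xi)+\zeta'/\tau)\leq\Lambda^3\rho=A\rho/2.$$
For the points $\xi$ with these two properties, we use Proposition \ref{classes}(ii). For the others, we take the geometric mean of the two bounds, and note that $\Lambda^{-L}=\delta^{n+1}\leq T^{-1}(T\rho)^{m/2}$. We obtain
$$|\widehat h(\zeta)|\leq CA^{1+m/2}\om^{-1/2}\,T^{-1}(T\rho)^{m/2}\,(1+\rho|\zeta|)^{-n-1}.$$
Lemma \ref{sobolev}, condition (\ref{frostman}) and the Cauchy--Schwarz inequality give
\begin{equation}\label{L2}
I\leq CA^{1+m/2}\om^{-1/2}\,(T\rho)^{\frac m2-1}\big(\ell|X|\,\|f\|_1\big)^{1/2}.
\end{equation}

\noindent{\it Step 3: conclusion.} Take the geometric mean of (\ref{L1}) and (\ref{L2}) with weights $1-\frac2m$ and $\frac2m$. The powers of $T\rho$ cancel, and
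$$I\leq CA^2\om^{-\frac1m}(\ell|X|)^{\frac1m}\|f\|_1^{1-\frac1m}.$$
The function $u_N$ is bounded and supported in $C\ball$. It contributes at most $C\min\{\|f\|_1,\ell|X|\}$, which obeys the same bound. Since $f\geq0$ and $A^2\Lambda=4\delta^{-7/N}$, inequality (\ref{highlow}) completes the proof. \done

We next remove condition (\ref{frostman}) and allow all dilations. Put $\Gamma(\xi)=(\xi,\phi(\xi))$.

\begin{proposition}\label{global}
Let $0<\epsilon<\frac12$. Let $E,X\subset\bbR^n$ have positive finite measure, and put $\eta=|E|/|X|$. Let $t:X\to(0,\infty)$ be measurable with finitely many values. There is $X'\subset X$ with $|X'|\geq|X|/2$ such that the function
$$F(\xi)=\frac1{|X|}\int_{X'}1_E\big(x-t(x)\Gamma(\xi)\big)\,dx$$
satisfies
$$\int_{D_1}F\,J^{1/n}\,d\xi\leq C\eta^{\frac mn-\epsilon}.$$
\end{proposition}
\pf Since $F\leq1$ and $\int_{D_1}J^{1/n}\leq C$, we may assume that $\eta$ is smaller than any given constant.

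Let $\{Q\}$ be the Calder\'on--Zygmund dyadic cubes of $1_E$ at height $C_1\eta<1$. They are disjoint and cover almost all of $E$. Moreover $|E\cap Q|\leq2^nC_1\eta|Q|$ and $\sum|Q|\leq|X|/C_1$. Let $E_i$ be the part of $E$ in the cubes of side $2^i$. Put
$$X'=X\setminus\bigcup_QC_2Q,\qquad X_j=\{x\in X':\ 2^j\leq t(x)<2^{j+1}\},$$
where $C_2Q$ is the concentric dilate. Choose $C_2$ so large that $x-t(x)\Gamma(\xi)\notin E_i$ whenever $x\in X_j$, $\xi\in D_1$ and $i>j$. Then take $C_1=2C_2^n$, so that $|X'|\geq|X|/2$.

Let $\eta^m\leq\om\leq1$ and $\eta\leq\lambda\leq1$. Let $\psi$ be the test function for $\om$, and put $G_\om=D_1\cap\{\psi=\phi\}$. We claim that
\begin{equation}\label{level}
|\{\xi\in G_\om:\ F(\xi)>\lambda\}|\leq C\eta^{1-\epsilon}\,\om^{-1/m}\lambda^{-n/m}.
\end{equation}
To prove this, put $d=\lceil8m\log_2(1/\eta)\rceil$ and
$$e_j=\sum_{i\leq j-d}1_{E_i},\qquad f_j=\sum_{j-d<i\leq j}1_{E_i}.$$
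For $x\in X_j$, we may replace $1_E$ by $e_j+f_j$ in the definition of $F$. Note that $\sum_j\|f_j\|_1\leq d|E|$.

\vskip 2mm\noindent{\it Step 1: the concentrated part of $f_j$.} Let $\ell=C_3d\eta/\lambda$. Let $W_j$ be the union of all open balls, of any radius $s\leq2^j$, on which $f_j$ has integral greater than $\ell2^js^m$. By Vitali's lemma, $W_j$ is covered by balls of radii $5s_l$, where $s_l\leq2^j$ and $\sum_ls_l^m\leq\|f_j\|_1/(\ell2^j)$.

Fix $\xi\in D_1$. The points $x\in X_j$ with $x-t(x)\Gamma(\xi)\in W_j$ lie in tubes of radii $5s_l$ and length $C2^j$. Summed over $j$, their measure is at most $Cd|E|/\ell$. For large $C_3$, this is at most $\lambda|X|/2$.

Put $f_j'=f_j(1-1_{W_j})$. Since $\Gamma(\xi)=(\xi,\psi(\xi))$ on $G_\om$, Chebyshev's inequality gives
\begin{equation}\label{cheb}
\frac\lambda2\,|\{\xi\in G_\om:F(\xi)>\lambda\}|\leq\frac1{|X|}\sum_j\int_{X_j}\nu_{t(x)}*(f_j'+e_j)(x)\,dx.
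\end{equation}

\noindent{\it Step 2: the rest of $f_j$.} By construction, $f_j'(2^j\cdot)$ satisfies (\ref{frostman}). Apply Proposition \ref{local}, rescaled by $2^j$, with $\delta=\eta^{4m}$ and $N\geq56m/\epsilon$. Sum over $j$ by H\"older's inequality. The terms $f_j'$ contribute to the right side of (\ref{cheb}) at most
$$C\eta^{-\epsilon/2}\om^{-\frac1m}\ell^{\frac1m}(d\eta)^{1-\frac1m}+C\om^{-\frac12}\eta^m(d\eta)^{\frac12}\leq C\eta^{1-\epsilon}\om^{-\frac1m}\lambda^{-\frac1m}.$$

\noindent{\it Step 3: the terms $e_j$.} Let $v_i$ be the sum of $(1_E-|E\cap Q|/|Q|)1_Q$ over the cubes of side $2^i$. Then $\sum_i\|v_i\|_2^2\leq|E|$, and $e_j-\sum_{i\leq j-d}v_i$ lies between $0$ and $C\eta$.

For $i\leq j-d$, put $s=2^{(i-j)/2}$. On each cube, $v_i$ has integral zero and $L^1$ norm at most $C\eta|Q|$. Hence, for $2^j\leq t<2^{j+1}$,
$$|\varphi_{st}*v_i|\leq C\eta\,\frac{2^i}{st}\leq C\eta s.$$
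We split $\nu$ into $\nu*\varphi_s$ and $\nu-\nu*\varphi_s$, and use Lemma \ref{crude} for the second part. Summing over $i$,
$$\int_{X_j}\nu_{t(x)}*e_j(x)\,dx\leq C\eta|X_j|+C\om^{-1/2}|X_j|^{1/2}\sum_{i\leq j-d}2^{(i-j)/8}\|v_i\|_2.$$
The sum over $j$ is at most $C\eta|X|+C\om^{-1/2}2^{-d/8}(|X||E|)^{1/2}\leq C\eta|X|$. Together with (\ref{cheb}) and Step 2, this proves (\ref{level}).

\vskip 2mm\noindent{\it Step 4: H\"older's inequality.} For the dyadic numbers $\om\in[\eta^m,1]$, put
$$U_\om=G_\om\setminus\bigcup_{\om'>\om}G_{\om'},$$
the union being over dyadic $\om'\leq1$. Proposition \ref{test}(i), applied with $2\om$, gives $\int_{U_\om}J\leq C\om$; for $\om=1$ this bound is trivial. The rest $U$ of $D_1$ satisfies $\int_UJ\leq C\eta^m$. Thus $\int_UFJ^{1/n}\leq C\eta^{m/n}$. The set where $F\leq2\eta$ contributes at most $C\eta$.

For dyadic $\lambda\in[\eta,1]$, let $V=U_\om\cap\{\lambda<F\leq2\lambda\}$. By H\"older's inequality and (\ref{level}),
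$$\int_VFJ^{1/n}\leq2\lambda\Big(\int_VJ\Big)^{\frac1n}|V|^{\frac mn}\leq C\lambda\,\om^{\frac1n}\Big(\eta^{1-\epsilon}\om^{-\frac1m}\lambda^{-\frac nm}\Big)^{\frac mn}=C\eta^{(1-\epsilon)\frac mn}.$$
There are at most $C\log^2(1/\eta)$ pairs $(\om,\lambda)$, and the proposition follows. \done

\begin{theorem}\label{main}
Let $n\geq3$, and let $K\subset R\ball$ be a convex body which contains a ball of radius $1/R$. For every $r>n/(n-1)$,
$$\|\cM_{1/n}f\|_r\leq C(n,r,R)\,\|f\|_r.$$
\end{theorem}
\pf Dilate $K$ by $5R$. It then contains a ball of radius $5$ about some point $z$. After any rotation, put $\xi_0=z'$. The lower boundary of $K$ over the interior of $D_5$ is the graph of a function $\phi$ as in Section \ref{s3}, with $C_0=5R^2$. A point $a\in\partial K$ lies on $\Gamma(D_1)$ whenever the direction of $a-z$ is within $c(R)$ of $-e_n$. So $C(n,R)$ such pieces cover $\partial K$. On each of them, $\kappa^{1/n}d\cH^{n-1}\leq CJ^{1/n}d\xi$. It suffices to bound
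$$\cM f(x)=\max_t\int_{D_1}|f(x-t\Gamma(\xi))|\,J(\xi)^{1/n}\,d\xi,$$
where $t$ ranges over a finite set.

Let $E$ have finite measure, and let $X\subset\{\cM1_E>\lambda\}$ have positive finite measure. For $x\in X$, let $t(x)$ be the least maximizing value of $t$. Proposition \ref{global} and Fubini's theorem give
$$\frac\lambda2\leq C\Big(\frac{|E|}{|X|}\Big)^{\frac mn-\epsilon}.$$
Thus $\cM$ is of restricted weak type $(r,r)$ with $\frac1r=\frac mn-\epsilon$, for every small $\epsilon>0$. It is also bounded on $L^\infty$. The Marcinkiewicz interpolation theorem, in its restricted weak type form \cite[Chapter V]{SteinWeiss}, completes the proof. \done

\noindent{\bf Remark.} For $K=\ball$ the operator is unbounded when $r\leq n/(n-1)$ \cite{Stein1976}. So the range of $r$ is exact. The assumption $n\geq3$ enters in (\ref{decay}) and in the choice of the weight $1-\frac2m\geq0$.

\section{Cyclic inequalities and the $L_p$ affine maximal operators}\label{s5}

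The following is the pointwise analogue of the cyclic inequalities in \cite[Section 5]{Ye}.

\begin{proposition}\label{cyclic}
Let $0<\theta\leq1$ and $\gamma=\frac\theta n+(1-\theta)\gamma'$, where $I=\int_{\partial K}\kappa^{\gamma'}d\cH^{n-1}<\infty$. Then
$$\cM_\gamma f\leq I^{1-\theta}\big(\cM_{1/n}(|f|^{1/\theta})\big)^\theta.$$
In particular, $\cM_\gamma$ is bounded on $L^r$ for $\frac1r<\frac{(n-1)\theta}n$, with norm at most $C(n,r,\theta,R)I^{1-\theta}$.
\end{proposition}
\pf Write $|f|\kappa^\gamma=(|f|^{1/\theta}\kappa^{1/n})^\theta(\kappa^{\gamma'})^{1-\theta}$ and use H\"older's inequality. Then apply Theorem \ref{main} with the exponent $r\theta$. \done

\begin{theorem}\label{range}
Let $n\geq3$ and $0<\gamma<1$.\\
(i). If $\frac1r<\min\{(n-1)\gamma,\,1-\gamma\}$, then $\|\cM_\gamma f\|_r\leq C(n,\gamma,r,R)\|f\|_r$ for all $K$ as in Theorem \ref{main}.\\
(ii). If $\frac1r>\min\{(n-1)\gamma,\,1-\gamma\}$, then $\cM_\gamma$ is unbounded on $L^r$ for some origin-symmetric convex body.
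\end{theorem}
\pf (i). For $\gamma\leq1/n$, use Proposition \ref{cyclic} with $\gamma'=0$ and $\theta=n\gamma$. For $\gamma>1/n$, use it with $\gamma'=1$ and $\theta=n(1-\gamma)/(n-1)$. In both cases $I\leq C(n,R)$.

\vskip 2mm\noindent (ii). Choose $\beta$ with $\min\{m\gamma,1-\gamma\}<\beta<1/r$. Then choose $q>1$, close to $1$ or large, so that
\begin{equation}\label{choice}
q\beta\geq1-\gamma+m\gamma(q-1).
\end{equation}
Let $K=\{y:(|y'|-1)_+^q+|y_n|\leq1\}$. Its lower boundary contains the points $a$ with $|a'|=1+s$ and $a_n=-1+s^q$. For small $s>0$, the curvature there is comparable to $s^{m(q-1)-1}$.

The function $f(y)=|y_n|^{-\beta}1_{\{|y|<10\}}$ belongs to $L^r$. For $|x'|\leq1$ and $-2\leq x_n\leq-1$, take $t=-x_n$. The last coordinate of $x-ta$ is then $-ts^q$. By (\ref{choice}),
$$\cM_\gamma f(x)\geq c\int_0^{1/2}s^{\gamma(m(q-1)-1)-q\beta}\,ds=\infty.$$
Since $f$ is an increasing limit of continuous functions with compact support, $\cM_\gamma$ is unbounded on $L^r$. \done

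\noindent{\bf Remark.} Thus $\gamma=1/n$ is the only power for which the full range $r>n/(n-1)$ holds for all convex bodies. If $\kappa$ is bounded, for instance if $\partial K$ is of class $C^2$, then Theorem \ref{main} gives this range for all $\gamma\geq1/n$. Lee and Oh \cite{LeeOh} showed that $\gamma<1/n$ can fail even for analytic hypersurfaces.

\begin{corollary}\label{affine}
Let $n\geq3$ and $p>0$, and let $K$ have its centroid or its Santal\'o point at the origin. If $r>\frac{n+p}{\min\{n,(n-1)p\}}$, then
$$\Big\|\sup_{t>0}\int_{\partial K}|f(\cdot-ta)|\,d\mu_p(K,a)\Big\|_r\leq C(n,p,r)\,|K|^{\frac{n-p}{n+p}}\|f\|_r.$$
\end{corollary}
\pf By (\ref{covariance}), the inequality is invariant under linear changes of variables. Either $K$ or its polar body has centroid at the origin, so $-K\subset nK$. John's theorem for $K\cap(-K)$ therefore allows us to assume $\ball\subset K\subset n^{3/2}\ball$. Then $|K|$ and $\langle a,N_K(a)\rangle$ are comparable to $1$. Apply Theorem \ref{range}(i) with $\gamma=p/(n+p)$. \done

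\noindent{\bf Remark.} By Theorem \ref{range}(ii), the threshold for $r$ cannot be lowered. For Blaschke's affine surface measure, $p=1$, it is $(n+1)/(n-1)$. The case $r=\infty$ is the $L_p$ affine isoperimetric inequality, apart from the value of the constant.

\vskip 2mm
Negative values of $p$ give information on the undamped operator.

\begin{corollary}
Let $n\geq3$ and $K\in\cK_0$.\\
(i). If $-n<p<0$ and $as_p(K)<\infty$, then $\cM_0$ is bounded on $L^r$ for $r>1+\frac n{(n-1)|p|}$.\\
(ii). If $\kappa\geq c>0$ almost everywhere on $\partial K$, then $\cM_0$ is bounded on $L^r$ for $r>n/(n-1)$.
\end{corollary}
\pf (i). Put $\alpha=|p|/(n+p)$. The hypothesis says that $\kappa^{-\alpha}$ is integrable on $\partial K$. Apply Proposition \ref{cyclic} with $\gamma'=-\alpha$ and $\theta=n\alpha/(1+n\alpha)$, so that $\gamma=0$. The resulting range is
$$r>\frac{1+n\alpha}{(n-1)\alpha}=1+\frac n{(n-1)|p|}.$$

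\noindent (ii). Here $\cM_0f\leq c^{-1/n}\cM_{1/n}f$, and Theorem \ref{main} applies. \done

\end{document}
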